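\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Theorem \ref{main}}
\newtheorem*{unknottingtheorem}{Theorem \ref{unknotting}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb Q}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Tangle replacements and persistent foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A knot is persistently foliar if every non-meridional slope on its exterior is the boundary slope of a co-oriented taut foliation. Delman and Roberts conjectured that this holds for every knot with no non-trivial L-space or reducible surgery. We prove their conjecture for knots with unknotting number one: apart from the trefoils, all of them are persistently foliar. More generally, suppose that $K$ is obtained from $K'$ by replacing a trivial 2-tangle with any linked 2-tangle joining the same pairs of points. We show that either $K$ is persistently foliar or the tangle ball meets a minimal genus Seifert surface for $K'$ in two standard discs. The proof treats $K'$ as the result of attaching a 2-handle along a suture, and turns a failure of tautness after that attachment into a foliation.
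\end{abstract}

\maketitle

\section{Introduction}

Suppose that $K'\subset S^3$ is a knot and that $B$ is a ball meeting it in a trivial 2-tangle. Let $b\subset\partial B$ be the boundary of the disc separating the two strands. Replacing the strands by any two disjoint arcs in $B$ that join the same pairs of points produces a knot $K$. We call this a \emph{proper replacement} in $B$. It is \emph{linked} if $b$ does not bound a disc in $B\setminus K$; if $b$ does bound one, then $K$ is just $K'$ with local knots tied in it. A crossing change is the simplest linked proper replacement. A Seifert surface for $K'$ is \emph{standard} if it meets $B$ in two discs, each bounded by a strand and an arc of $\partial B\setminus b$.

Following Delman and Roberts \cite{DR1}, a knot is \emph{persistently foliar} if, for every rational slope $r$ other than the meridian, its exterior has a co-oriented taut foliation meeting the boundary transversely in circles of slope $r$. Every non-trivial surgery on such a knot has a co-oriented taut foliation. We prove:

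\begin{theorem}\label{main}
Suppose that $K$ is obtained from $K'$ by a linked proper replacement. Then either $K$ is persistently foliar or $K'$ has a standard Seifert surface of minimal genus.
\end{theorem}

The second alternative is needed, as the trefoil shows. Nothing is assumed about fibrations, diagrams or hyperbolicity, and the new tangle can be as complicated as we like.

The L-space conjecture \cite{BGW,Ju} predicts that an irreducible rational homology sphere has a co-oriented taut foliation exactly when it is not an L-space, and exactly when its fundamental group is left-orderable. Its form for knots, stated by Delman and Roberts \cite{DR1}, is that a knot in $S^3$ is persistently foliar if and only if it has no non-trivial L-space or reducible surgery. Theorem \ref{main} lets us settle this for knots with unknotting number one.

\begin{theorem}\label{unknotting}
Every knot with unknotting number one, other than the two trefoils, is persistently foliar.
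\end{theorem}

Previously, Gabai \cite{G3} realized the slope $0$ for every non-trivial knot, and Li and Roberts \cite{LR} realized an unspecified interval around it. Persistent foliations were known for fibered knots with fractional Dehn twist coefficient zero \cite{Ro,DR2}, for many composite knots \cite{DR2}, and for knots whose minimal genus surface has a suitable twisted band as a plumbing summand \cite{DR1}. They were also known for Whitehead doubles \cite{Sa1}, for knots with certain diagrams \cite{Sa2}, and for $(1,1)$-knots that are not L-space knots \cite{Lyu}. See \cite{DR1} for alternating and Montesinos knots, and \cite{LN,Nie,SZ} for recent related work. These results cover the genus one case of Theorem \ref{unknotting}, and we quote them for that case. In higher genus the theorem appears to be new.

Theorem \ref{main} also applies beyond unknotting crossing changes. Write $g(K)$ for the Seifert genus.

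\begin{corollary}\label{further}
A knot $K$ is persistently foliar in each of the following cases.
\begin{enumerate}
\item Some crossing change lowers $g(K)$ by at least two.
\item $K$ is obtained from the unknot by a linked proper replacement in $B$, and the two strands outside $B$ are not parallel.
\item $K$ is hyperbolic, is not two-bridge, and can be unknotted by replacing one rational tangle with another that joins the same pairs of points.
\end{enumerate}
\end{corollary}

For all of these knots, no non-trivial surgery is an L-space \cite{OS,Bo,KR}. The $1/n$ surgeries with $n\ne0$ have left-orderable fundamental group \cite{BB}, so they satisfy the whole L-space conjecture. We do not prove left-orderability for other slopes, and we do not prove the conjecture of Delman and Roberts for all knots.

Our starting point is the method Taylor \cite{T1} uses to compare two closures of a tangle. He views one closure as a 2-handle attached along a curve $b$ in the genus two boundary of the tangle exterior, and completes $b$ to three sutures that cut this boundary into two pairs of pants. A theorem from \cite{T2,T3} then gives a dichotomy: either the cocore of the handle can be moved off a minimal genus Seifert surface, or essential surfaces satisfy an inequality. We use the same sutures and prove a similar dichotomy, with a foliation in place of the inequality.

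Several other ideas are borrowed. Lemma \ref{level} is Gabai's argument from \cite{G2}, and our way of following a surface through a hierarchy is Scharlemann's \cite{Sch}. The operations on foliations come from \cite{G1,G4}. The closest earlier construction is the double-diamond replacement of \cite{DR1}, from which we take the idea of surrounding the knot by a solid torus with two meridional cusps. That construction needs the second surface of a hierarchy to be in a special position, whereas the corresponding surface here appears at an unknown depth. That a single tangle can force laminations in the knots containing it was observed by Brittenham \cite{Br}.

\subsection{Notation}
Surfaces are compact and orientable, except that leaves may be non-compact. We let $I=[0,1]$, and $\eta(\cdot)$ denotes a regular neighborhood. Foliations are co-oriented and of class $C^0$; their leaves can be smoothed by \cite{Ca}. A foliation is \emph{taut} if every leaf meets a closed transversal. For orientation-preserving homeomorphisms $f,g$ of intervals, $f*g$ is the homeomorphism obtained by placing the intervals end to end, and $f\cong g$ means that $f$ and $g$ are conjugate by an orientation-preserving homeomorphism.

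\subsection{Outline}
Section \ref{background} reviews sutured manifolds. Section \ref{pockets} introduces foliations with a \emph{pocket}, a solid torus left unfoliated next to one suture. Section \ref{indextwo} shows that a certain annulus gives rise to such a foliation, and Section \ref{exterior} finds that annulus in the exterior of our tangle. In Section \ref{proof} we use the pocket to close up the foliation in each surgered manifold, proving Theorem \ref{main}. Section \ref{applications} deduces Theorem \ref{unknotting} and Corollary \ref{further}.

\section{Background on sutured manifolds}\label{background}

A \emph{sutured manifold} is a compact oriented 3-manifold $M$ with disjoint curves $\gamma\subset\partial M$ dividing $\partial M$ into surfaces $R_+$ and $R_-$, co-oriented outward and inward respectively. It is \emph{taut} if $M$ is irreducible and $R_\pm$ are incompressible and Thurston norm minimizing in $H_2(M,\gamma)$.

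Let $S\subset M$ be a co-oriented, properly embedded surface transverse to $\gamma$. We write $M|S$ for the sutured manifold obtained by cutting along $S$, adding the outward face $S_+$ to $R_+$ and the inward face $S_-$ to $R_-$. Each component of $\partial S\cap R_+$ has a \emph{smooth side}, where $R_+$ continues into $S_+$, and a \emph{cusp side}, where a new suture separates $R_+$ from $S_-$. The same holds in $R_-$ with the signs exchanged. If two surfaces meet transversely, then decomposing along one and then along what remains of the other gives the same result in either order.

A \emph{product disc} is a disc meeting $\gamma$ twice. A \emph{product annulus} has one boundary circle in each of $R_\pm$; we always take these circles to be essential.

\begin{definition}
A \emph{piece} of the decomposition along $S$ is a component of $R_\pm$ cut along $\partial S$. Consider a piece that is not on the cusp side of any arc or circle. It is a \emph{sink} if it meets no suture. If a suture $b$ has been marked, it is a \emph{$b$-sink} if it meets $b$ and no other suture.
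\end{definition}

We use three results of Gabai and Scharlemann. See \cite[Lemma 3.12, Theorem 4.2]{G1}, \cite[Lemma 0.4 and the proof of Theorem 1.8]{G2} and \cite[Sections 3 and 4]{Sch}.

\begin{theorem}[Gabai, Scharlemann]\label{GS}
\leavevmode
\begin{enumerate}
\item If $S$ is a product disc or product annulus, then $M$ is taut if and only if $M|S$ is.
\item Suppose that no circle of $\partial S\cap R_\pm$ bounds a disc in $R_\pm$ or in $S$. If $M|S$ is taut, then either $M$ is taut or it has a solid torus component without sutures.
\item Let $M$ be taut, and let $T$ be empty or a torus component of $R_+$. There are taut sutured manifolds $M=M_0,\dots,M_n$ with $M_i=M_{i-1}|S_i$ and $H_2(M_n,\partial M_n\setminus T)=0$. Each $S_i$ is disjoint from $T$, has no separating closed component, and is a product disc, a product annulus or a conditioned surface.
\end{enumerate}
\end{theorem}

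The only property of a \emph{conditioned} surface that we need is this: apart from circles parallel to, and oriented like, the sutures, no collection of circles of $\partial S\cap R_\pm$ is null-homologous in $H_1(R_\pm,\partial R_\pm)$. We call the sequence in (3) a \emph{hierarchy relative to $T$}. When $T$ is empty we simply call it a \emph{hierarchy}, and then $M_n$ consists of balls with one suture each.

We apply (3) only when $M\subset S^3$ and each component of $M$ has exactly one boundary component other than $T$, which carries sutures. The hierarchy then has the following properties.
\begin{enumerate}
\item[(H1)] Each $S_i$ is incompressible and has no closed component, and no circle of $\partial S_i\cap R_\pm$ is null-homotopic.
\item[(H2)] Every sink has positive genus.
\item[(H3)] Each component of $M_i$ has exactly one boundary component other than $T$, and it carries sutures.
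\end{enumerate}
Indeed, (H1) follows from tautness and the fact that closed surfaces in $S^3$ separate. Conditioned surfaces and product discs have no sinks, and a sink of a product annulus has a single, essential, boundary circle. This gives (H2). Since every component of $S_i$ has boundary, cutting along it creates no new component of the complement in $S^3$, and the first part of (H3) follows. If that boundary component had no sutures, it would be a torus by tautness. When it first appeared it would contain a sink, contrary to (H1) and (H2).

\section{Foliations with pockets}\label{pockets}

In this section we thicken each suture $c$ to an annulus $A(c)$, and we assume that $R_\pm$ have no closed components. A \emph{foliation} of a sutured manifold is tangent to $R_\pm$, with the given co-orientation, and transverse to the suture annuli. On each of these annuli it is the suspension of a homeomorphism of $I$, its \emph{holonomy}.

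We often use flat $I$-bundles over a connected surface with boundary. The holonomy of such a bundle can be prescribed on all but one of the boundary components. If the surface has positive genus it can be prescribed on all of them, because every orientation-preserving homeomorphism of $I$ is a commutator; see \cite[Section 3]{Li}. A compact leaf of a flat $I$-bundle projects homeomorphically to the base.

\begin{definition}
Let $b$ be a suture of infinite order in $H_1(M)$. A \emph{pocket} at $b$ is a solid torus $G=(\text{octagon})\times S^1\subset M$ with the following property. Its boundary annuli are, in cyclic order,
\[
v_0,\ f_0,\ v_1,\ f_1,\ v_2,\ f_2,\ v_3,\ f_3,
\]
and $G\cap\partial M=v_0$ is an essential subannulus of the interior of $A(b)$.

A \emph{foliation with a pocket} is a foliation of the closure of $M\setminus G$ that behaves as above along $\partial M$, is tangent to each $f_i$, and meets $v_1,v_2,v_3$ transversely in circles. We require $G$ to be a sutured solid torus with suture annuli $v_i$, the co-orientation pointing out of $G$ along $f_0,f_2$ and into $G$ along $f_1,f_3$.

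A foliation, with or without a pocket, is \emph{good} if every compact leaf that misses the suture annuli has negative Euler characteristic. When there is a pocket at $b$, we also require this of compact leaves that meet only $A(b)$ among the suture annuli.
\end{definition}

The next lemma is Gabai's construction \cite[Section 5]{G1}, with some attention paid to compact leaves.

\begin{lemma}\label{pullback}
Suppose that $S\subset M$ has no closed components, and that every sink has positive genus and no boundary circle that is null-homotopic in $M$.
\begin{enumerate}
\item If $M|S$ has a good foliation, so does $M$.
\item Let $b$ be a suture of infinite order in $H_1(M)$ that misses $\partial S$. Suppose that the image in $\pi_1(M)$ of the fundamental group of each $b$-sink is larger than $\langle b\rangle$. If $M|S$ has a good foliation with a pocket at $b$, so does $M$.
\end{enumerate}
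\end{lemma}

\begin{proof}
Glue $S_+$ back to $S_-$. The foliation is now tangent to the pieces. Along each component of $\partial S\cap R_\pm$ there is a transverse step, facing the smooth side, which is part of a suture annulus of $M|S$.

Over each piece $\Pi$ attach a stack of flat bundles $\Pi\times I_1,\Pi\times I_2,\dots$, which we call \emph{layers}. Along each component of $\partial S\cap R_\pm$, glue the first layer on the smooth side to the step, and glue layer $k+1$ on the smooth side to layer $k$ on the cusp side. This prescribes the holonomy of a layer only on those circles of $\partial S$ for which $\Pi$ is on the smooth side. If these make up all of $\partial\Pi$, then $\Pi$ is a sink and has positive genus. So the layers can be chosen inductively. Adding $R_\pm$ as limit leaves gives a foliation of $M$. In case (2) the pocket is undisturbed.

Let $\Lambda$ be a compact leaf that misses the suture annuli, except possibly $A(b)$ in case (2). It is not a component of $R_\pm$, since these have boundary and $b$ alone bounds no surface. If $\Lambda$ does not meet the layers, it is a leaf of the same kind in $M|S$, so $\chi(\Lambda)<0$.

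Otherwise, $\Lambda$ contains a copy of a piece. Whenever that piece is on a cusp side, $\Lambda$ continues into a higher layer. By compactness, $\Lambda$ contains a copy of a sink or a $b$-sink. In the first case $\Lambda$ has positive genus, and it is not a torus because the boundary of the sink is not null-homotopic. In the second case $\Lambda$ has a boundary circle parallel to $b$ and the image of $\pi_1(\Lambda)$ is larger than $\langle b\rangle$, so $\Lambda$ is neither a disc nor an annulus. In both cases $\chi(\Lambda)<0$.
\end{proof}

Starting from product foliations on balls and working back through a hierarchy, we see that \emph{each of our taut sutured manifolds has a good foliation}. Note also that a product disc has no sinks, and has no $b$-sinks if it misses $b$.

All of our pockets come from the following lemma.

\begin{lemma}\label{parallel}
Suppose that $M$ has a good foliation. Let $M^\#$ be obtained from $M$ by adding two parallel sutures along a curve in $R_\pm$ of infinite order in $H_1(M)$, and let $b$ be either one of them. Then $M^\#$ has a good foliation with a pocket at $b$.
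\end{lemma}

\begin{proof}
Take a boundary-parallel annulus cutting off a solid torus that contains the two new sutures. For one co-orientation, it decomposes $M^\#$ into $M$ and a solid torus $G'$ with four longitudinal sutures, one of which is $b$. There are no sinks, since $b$ has infinite order and $R_\pm$ has no closed component in $M$. The two pieces meeting $b$ are not $b$-sinks: one meets the other new suture, and the other is on a cusp side.

Let $G$ be a smaller copy of $G'$, meeting $\partial G'$ only in a subannulus of $A(b)$. Foliate the rest of $G'$ by annuli. Four families run parallel to the four components of $R_\pm(G')$, and three run from $v_1,v_2,v_3$ out to the corresponding suture annuli. Every leaf meets a suture annulus other than $A(b)$, so this foliation is good. Now apply Lemma \ref{pullback}.
\end{proof}

\section{Surfaces of index two}\label{indextwo}

Throughout this section, $M$ is taut and comes with a hierarchy $S_1,\dots,S_n$. We put $S=S_1$ and $M'=M|S$, with sutures $\gamma'$ and regions $R'_\pm$. The \emph{index} of a surface $Q$ is
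\[
I(Q)=|\partial Q\cap\gamma|-2\chi(Q).
\]
We consider co-oriented embedded surfaces $\Sigma\subset M$ of two types.
\begin{enumerate}
\item[(D)] $\Sigma$ is a union of properly embedded discs, each meeting $\gamma$, and $I(\Sigma)\le2$.
\item[(A)] $\Sigma$ is the union of an annulus $\Sigma_0$ and some product discs. One boundary circle $\ell$ of $\Sigma_0$ lies in $\partial M$ and meets $\gamma$ twice. The other, $C$, has infinite order in $H_1(M)$ and is \emph{level}. This means that either $C\subset R_\pm$, or $C$ lies in the interior of $M$ and, for some $j$, misses $S_1,\dots,S_{j-1}$ and is a circle of transverse intersection of $\Sigma_0$ with $S_j$.
\end{enumerate}
For a sign $\eps$, we write $\eps\Sigma$ for $\Sigma$ with the given or the opposite co-orientation.

A \emph{$\partial$-compression} of $\Sigma$ is a disc $E$, with interior disjoint from $\Sigma$, bounded by an arc in $\Sigma$ and an arc in $R_\pm$. Let $\Sigma^*$ be the result of surgering $\Sigma$ along $E$. We call $E$ \emph{essential} if no component of $\Sigma^*$ is a disc disjoint from $\gamma$. In that case every component of $\Sigma^*$ has index zero. Suppose that $\Sigma$ is properly embedded and that the second arc lies in $R_+$. If $\eps$ is chosen so that $E$ meets the inward face of $\eps\Sigma$, then
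\begin{equation}\label{compress}
\text{$E$ is a product disc in $M|\eps\Sigma$, and decomposing along it gives $M|\eps\Sigma^*$.}
\end{equation}
The same holds for $R_-$, using the outward face.

\begin{lemma}\label{normal}
If $\Sigma$ has no essential $\partial$-compression, then it can be isotoped so that:
\begin{enumerate}
\item $\partial\Sigma$ and $\partial S$ form no bigon in $R_\pm$;
\item every circle of $\Sigma\cap S$ is essential in $\Sigma$;
\item no component of $\Sigma$ cut along $S$ is a disc disjoint from $\gamma'$.
\end{enumerate}
The components in \textup{(3)} then have non-negative indices in $M'$, with sum $I(\Sigma)$.
\end{lemma}

\begin{proof}
We use isotopies that preserve $R_\pm$ and that fix $C$ if it lies in the interior. Minimize first $|\partial\Sigma\cap\partial S|$ and then $|\Sigma\cap S|$. This gives (1). It also gives (2) by an innermost disc argument, since $S$ is incompressible, $M$ is irreducible and $C$ is not null-homotopic.

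Suppose that (3) fails for a disc with boundary in $R'_+$, say. Since $M'$ is taut, this boundary bounds a disc $D\subset R'_+$. Passing to an innermost such disc, we may assume that the interior of $D$ misses $\Sigma$. By (H1), the curves along which $S_+$ is joined to $R_+$ meet $D$ only in arcs. There is at least one arc. Otherwise $D$ lies in $R_+$ or in $S_+$, contradicting the definition of $\Sigma$ or (2).

By (1), an outermost subdisc of $D$ lies in $S_+$, so it is a $\partial$-compression of $\Sigma$. By hypothesis, surgery along it splits off a disc with boundary in $R_+$. That disc is parallel into $R_+$ through a ball. The ball misses the other components of the surgered surface, because they all meet $\gamma$. Discarding the disc therefore gives a surface isotopic to $\Sigma$ with smaller $|\partial\Sigma\cap\partial S|$, a contradiction.

Finally, cutting along an arc raises $\chi$ by one, and each endpoint of the arc contributes exactly one new intersection with the sutures. So the total index is unchanged.
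\end{proof}

We say that $\Sigma$ is then \emph{normal}. We will decompose first along $\Sigma$, or a part of it, and then along what remains of $S$. Let us locate the sinks of this second decomposition.

Suppose a piece contains a face of a component $Q$ of $\Sigma$ cut along $S$, and $Q$ meets $\gamma'$. Then $\partial Q$ runs through both $R'_+$ and $R'_-$. So the piece either lies on a cusp side or meets a suture running along $\partial\Sigma\cap\partial M$. A sink containing no such face is not adjacent to the surface we cut along first, and so it is a sink of $S$ in $M$. Hence:
\begin{equation}\label{sinks}
\text{apart from the sinks of $S$, only components that miss $\gamma'$ can give sinks or $b$-sinks.}
\end{equation}
The sinks of $S$ satisfy the hypothesis of Lemma \ref{pullback}, by (H1) and (H2).

\begin{lemma}\label{discs}
If $\Sigma$ has type \textup{(D)}, then $M|\eps\Sigma$ has a good foliation for some $\eps$.
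\end{lemma}

\begin{proof}
If $I(\Sigma)=0$, then $M|\eps\Sigma$ is taut for both signs and the lemma holds. So assume that one disc meets $\gamma$ four times, and induct on $n$.

If $\Sigma$ has an essential $\partial$-compression, then $\Sigma^*$ consists of product discs, and we finish using \eqref{compress} and Lemma \ref{pullback}. This always happens when $n=0$. In that case some component of $R_+\setminus\partial\Sigma$ contains an arc joining the two arcs of that disc in $R_+$; the arc can be chosen to lie in a $\partial$-compression, after first discarding any product discs in its way. Discarding them is harmless, since they can instead be cut first, leaving a union of balls with one suture each.

Otherwise, make $\Sigma$ normal. Cutting it along $S$ gives a surface $\Sigma'\subset M'$ of type (D). By induction, $M'|\eps\Sigma'$ has a good foliation for some $\eps$. This manifold is obtained from $M|\eps\Sigma$ by decomposing along what remains of $S$, and Lemma \ref{pullback} applies by \eqref{sinks}.
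\end{proof}

Now let $\Sigma$ have type (A). Choose a core circle $b$ of $\Sigma_0$. Let $\Omega$ be the union of the product discs and the part of $\Sigma_0$ between $b$ and $\ell$. Remove the interior of $\eta(b)$ from $M$, assign the new torus to $R_+$, and decompose along $\eps\Omega$. We denote the result by $M\langle\eps\Sigma\rangle$. It does not depend on the choice of core. The decomposition creates one suture on the torus, and we call that suture $b$ as well.

Suppose we carry out the same construction with an annulus whose outer boundary $\ell'$ misses the sutures. Then the underlying manifold is unchanged, and
\begin{equation}\label{twosutures}
\text{the effect is to add two parallel sutures along $\ell'$, one of which is $b$.}
\end{equation}

\begin{proposition}\label{annulus}
If $\Sigma$ has type \textup{(A)}, then for some $\eps$ the sutured manifold $M\langle\eps\Sigma\rangle$ has a good foliation with a pocket at $b$.
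\end{proposition}

\begin{proof}
We induct on $n$. There is nothing to prove when $n=0$, since $C$ has infinite order in homology.

\medskip
\textbf{Case 1:} $\Omega$ has an essential $\partial$-compression in the exterior of $b$.

The surgered surface consists of product discs and an annulus whose outer boundary misses $\gamma$. Decomposing $M$ along those discs gives a taut sutured manifold. By \eqref{compress} and \eqref{twosutures}, for some $\eps$ a product disc decomposes $M\langle\eps\Sigma\rangle$ into that taut manifold with two parallel sutures added. Apply Lemmas \ref{parallel} and \ref{pullback}.

\medskip
From now on, assume that Case 1 does not hold. Since $b$ can be taken close to $C$, any essential $\partial$-compression of $\Sigma$ meets $\Sigma_0$ in a spanning arc. If there is no such compression, make $\Sigma$ normal.

\medskip
\textbf{Case 2:} $\Sigma$ has an essential $\partial$-compression, or $\Sigma_0\cap S$ contains a spanning arc.

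Here $C\subset R_\pm$, so $\Sigma$ is properly embedded. We claim that $M|\eps\Sigma$ has a good foliation for some $\eps$. If there is a compression, $\Sigma^*$ consists of product discs and we use \eqref{compress}. If there is a spanning arc, then $\Sigma$ cut along $S$ has type (D) in $M'$, and we use Lemma \ref{discs} and \eqref{sinks}. In both situations Lemma \ref{pullback} proves the claim.

Now decompose $M\langle\eps\Sigma\rangle$ along the part of $\eps\Sigma_0$ between $b$ and $C$. The result is $M|\eps\Sigma$ with two parallel sutures added in the inward face of $\eps\Sigma_0$, one of which is $b$. This decomposition has no sinks or $b$-sinks. To see this, note that a piece containing a face of $\Omega$ meets a suture along $\ell$ or along a product disc. The remaining piece that meets $b$ is on a cusp side. Any other sink would be bounded by $C$ alone, but $C$ has infinite order in homology. Apply Lemmas \ref{parallel} and \ref{pullback}.

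\medskip
\textbf{Case 3:} $\Sigma$ is normal and $\Sigma_0\cap S$ has no spanning arc.

Choose $b$ disjoint from $S$ and lying between $\ell$ and all the circles of $\Sigma_0\cap S$. Let $\Sigma_0'$ be the annular component of $\Sigma_0$ cut along $S$ that contains $b$, and let $\ell'$ be its boundary circle on the side of $\ell$. Cutting $\Omega$ along $S$ gives the annulus $\Omega'$ between $b$ and $\ell'$, together with a collection $\mathcal D$ of discs. Decomposing $M\langle\eps\Sigma\rangle$ along what remains of $S$ gives the same manifold as drilling $b$ out of $M'$ and decomposing along $\eps(\Omega'\cup\mathcal D)$. Call this manifold $M_\eps$.

\smallskip
\textbf{Case 3a:} $\ell'$ meets $\gamma'$.

The total index is two. Hence $\ell'$ meets $\gamma'$ twice, the other boundary circle of $\Sigma_0'$ misses $\gamma'$, and $\mathcal D$ consists of product discs. The other boundary circle either lies in $R'_\pm$ or is the interior curve $C$, so it is level for $S_2,\dots,S_n$. Thus $\Sigma'=\Sigma_0'\cup\mathcal D$ has type (A) in $M'$, and $M_\eps=M'\langle\eps\Sigma'\rangle$. We finish by induction, \eqref{sinks} and Lemma \ref{pullback}.

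\smallskip
\textbf{Case 3b:} $\ell'$ misses $\gamma'$.

Say $\ell'\subset R'_+$; the other case is symmetric. By Lemma \ref{discs}, $M'|\eps\mathcal D$ has a good foliation for some $\eps$. By \eqref{twosutures} and Lemma \ref{parallel}, $M_\eps$ has a good foliation with a pocket at $b$. By \eqref{sinks}, the only hypothesis of Lemma \ref{pullback} left to check concerns the piece $\Pi$ containing the outward face of $\eps\Omega'$. Suppose that $\Pi$ is a $b$-sink. We must find a loop in $\Pi$ that does not lie in $\langle b\rangle$.

By the choice of $b$, the curve $\ell'$ is not a circle of $\Sigma_0\cap S$. So it contains a subarc of $\ell\cap R_+$. Let $\Pi_0\subset\Pi$ be the component of $R_+$ cut along $\partial S\cup\partial\Omega$ that is adjacent to this subarc. Since $\Pi$ is a $b$-sink, $\partial\Pi_0$ consists of parts of $\partial S$ and subarcs of $\ell\cap\ell'$. Since $\Pi_0$ is not a bigon, it contains an arc $e$ with endpoints on $\ell\cap\ell'$ that is not parallel in $\Pi_0$ into one of these subarcs.

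The arc $e$ is not homotopic in $R_+$ into $\ell\cap R_+$. If it were, it would cobound a disc with a subarc of $\ell$. By Lemma \ref{normal}(1) and (H1), that disc would miss $\partial S$, and so it would lie in $\Pi_0$.

Close $e$ up to a loop in $\Pi$ using a path in $\Omega'$. If this loop lay in $\langle b\rangle$, then $e$ would be homotopic, in the exterior of $b$, to a path in $\Omega$. But $\Omega$ is incompressible and has no essential $\partial$-compression. By the loop theorem, that path would be homotopic in $\Omega$ into $\ell\cap R_+$. Since $R_+$ is incompressible, $e$ would then be homotopic in $R_+$ into $\ell\cap R_+$, a contradiction.
\end{proof}

\section{The tangle exterior}\label{exterior}

We return to $K'$, $B$ and $b$. \emph{In this section and the next, we assume that $K'$ has no standard Seifert surface of minimal genus.}

Let $N$ be the exterior, in the ball complementary to $B$, of the two outer strands of $K'$. Let $\mu_1,\mu_2$ be their meridians. Since $K'$ is connected, each outer strand runs from one side of $b$ to the other. So $b\cup\mu_1\cup\mu_2$ cuts the genus two surface $\partial N$ into two pairs of pants $P_\pm$, and makes $N$ a sutured manifold. Attaching a 2-handle along $b$ gives the exterior of $K'$.

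The manifold $N$ is irreducible. The group $H_1(N)$ is free on $\mu_1,\mu_2$, and $[b]=\pm\mu_1\pm\mu_2$. In particular $P_\pm$ are incompressible.

Glue $P_+$ to $P_-$, matching the two boundary circles next to each suture. This gives an irreducible manifold $X$ containing a pair of pants $P$. We may regard $X$ as the exterior of a link $J\cup b\subset S^3$. Here $J$ is obtained by closing up each outer strand separately inside $B$, and $b$ is an unknot linking each component of $J$ once. Let $T=\partial\eta(b)$. The slope of $\partial P$ on $T$ is the longitude of $b$, and we denote it by $b$ too. For a submanifold $Y\subset X$ containing $T$, let $Y(b)$ be the result of filling $T$ along that slope. Note that $Y(b)\subset S^1\times S^2$.

\begin{lemma}\label{surface}
There is a surface $F\subset X$, disjoint from $T$, with one boundary circle on each of the other two tori, such that:
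\begin{enumerate}
\item $F\cap P$ is a single arc, and cutting $F$ along it gives a surface $F_0\subset N$ that extends to a standard Seifert surface for $K'$;
\item $Y=X|F$ is taut, where the boundary tori of $X$ are assigned to $R_+$;
\item $Y(b)$ is not taut.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a curve in $\partial N$ that misses $b$ and crosses each $\mu_i$ once. After twisting along $\mu_1$ and $\mu_2$, it is null-homologous in $N$. A surface that it bounds closes up to a surface in $X$ with two boundary circles. Among all surfaces in $X$ with this oriented boundary and no closed components, let $F$ have maximal Euler characteristic. Then $F$ is incompressible and (2) holds.

After an isotopy, $F\cap P$ consists of one arc joining $\mu_1$ to $\mu_2$ and some circles parallel to $b$. Isotope the knot $b$ across $P$ until it has passed all these circles. This does not change the pair $(X,P)$ up to homeomorphism, and it removes the circles. Now $\partial F_0$ is null-homologous in $N$, misses $b$ and crosses each $\mu_i$ once, which gives (1).

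Cutting $P$ along $F$ gives an annulus in $Y$. It runs from $T$ to a curve $\ell$ that meets the sutures twice. In $Y(b)$ it caps off to a product disc, and decomposing along this disc gives the complement of the Seifert surface in (1). By our assumption, that surface does not have minimal genus, so its complement is not taut \cite{G1}. Now (3) follows from Theorem \ref{GS}(1).
\end{proof}

Let $M$ be obtained from $Y$ by putting $\eta(b)$ back, so that $M$ is the exterior of $J$ decomposed along $F$. Extend the annulus from the last proof to an annulus $\Sigma_0\subset M$ with boundary $\ell\cup b$. Since $b$ links $J$, it has infinite order in $H_1(M)$.

\begin{lemma}\label{level}
The sutured manifold $M$ is taut, and it has a hierarchy for which $\Sigma_0$ has type \textup{(A)}.
\end{lemma}

\begin{proof}
Let $Y=Y_0,\dots,Y_m$ be a hierarchy relative to $T$. By Theorem \ref{GS}(2), (H3) and Lemma \ref{surface}(3), $Y_m(b)$ is not taut. Hence neither is $Z(b)$, where $Z$ is the component of $Y_m$ containing $T$.

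By duality, $H_1(Z,T;\Q)=0$. So the other boundary component $T'$ of $Z$ is a torus, and $H_1(T;\Q)\to H_1(Z;\Q)$ is an isomorphism. Cut our annulus successively along the surfaces of the hierarchy, first removing inessential circles of intersection and keeping the component that meets $T$. We obtain an annulus in $Z$ from the slope $b$ on $T$ to an essential curve $c\subset T'$.

Thus $c$ bounds a disc in $Z(b)$. Cutting along that disc leaves a submanifold of $S^1\times S^2$ that is bounded by a sphere and has first Betti number zero. This must be a ball, so $Z(b)$ is a solid torus with meridian $c$. It has sutures, by (H3), and it is not taut. Therefore its sutures are parallel to $c$.

Let $M_i=Y_i\cup\eta(b)$. The component $Z\cup\eta(b)$ of $M_m$ is homeomorphic to $Z$ cut along the annulus, so it is irreducible. Its regions $R_\pm$ consist of annuli whose cores are homologous to $b$, so they are incompressible. Hence $M_m$ is taut, and by Theorem \ref{GS}(2) so is every $M_i$.

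In $M_m$, the knot $b$ is parallel to a suture, with the framing given by $\Sigma_0$. So it lies on a boundary-parallel product annulus, which we may take to be transverse to $\Sigma_0$ along $b$. Decompose along this annulus, and continue with any hierarchy. The curve $b$ is level for the resulting hierarchy of $M$.
\end{proof}

\begin{proposition}\label{outer}
After possibly exchanging the labels $P_\pm$, the sutured manifold $N$, with $R_\pm=P_\pm$, has a foliation with a pocket at $b$ such that:
\begin{enumerate}
\item every compact leaf has negative Euler characteristic;
\item the only compact leaves meeting $A(\mu_1)\cup A(\mu_2)$ are $P_\pm$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{level} and Proposition \ref{annulus}, $M\langle\eps\Sigma_0\rangle$ has a good foliation with a pocket at $b$, for some $\eps$. This manifold is $X$ decomposed along $F$ and then along what remains of $\eps P$. Reversing the order of the decompositions shows that it is $N|F_0$.

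Each of $P_\pm$ is a single piece of the decomposition along $F_0$, and that piece is on a cusp side. So Lemma \ref{pullback} applies, and every leaf that meets the layers is non-compact. Each suture of $N|F_0$ other than $b$ runs partly along $\partial F_0$, so every leaf that meets its annulus also meets the layers. This proves (2), and (1) follows because the foliation is good.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Here is the statement again.

\begin{maintheorem}
Suppose that $K$ is obtained from $K'$ by a linked proper replacement. Then either $K$ is persistently foliar or $K'$ has a standard Seifert surface of minimal genus.
\end{maintheorem}

\begin{proof}
Assume that the second alternative fails, and let $r$ be a rational slope on $K$ other than the meridian. Let $W$ be the exterior of $K\cap B$ in $B$, and let $V$ be the surgery solid torus. After shrinking $N$ and $W$ away from $b$, we have
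\[
S^3_r(K)=N\cup W\cup V\cup\eta(b).
\]
We will foliate the first three parts, make the foliations agree, and then extend over $\eta(b)$ and the pocket.

\medskip
\textbf{Step 1:} Foliating $N$, $W$ and $V$.

Give $N$ the foliation of Proposition \ref{outer}, with pocket $G$. Choose a leaf $L$ that meets the interior of $v_2$ and contains none of the annuli $f_i$. Thicken it to a product-foliated bundle $L\times I$, as in \cite[Section 2]{G4}. The conclusions of Proposition \ref{outer} still hold.

Since the replacement is proper, one strand of $K\cap B$ has both ends in $P_+$ and the other has both ends in $P_-$. So $b$ divides $\partial W$ into two once-punctured tori, each consisting of one of $P_\pm$ and a tube around a strand. Make $W$ a sutured manifold with suture $b$, co-orienting $P_\pm$ as in $N$. It is irreducible. If either once-punctured torus were compressible or failed to minimize the norm, then $b$ would bound a disc in $W$. The replacement is linked, so $W$ is taut. Give it a good foliation.

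The torus $\partial V$ consists of $A(\mu_1)$, $A(\mu_2)$ and the two tubes in $\partial W$. The co-orientation points out of $V$ along one tube and into $V$ along the other. So $V$ is a sutured solid torus whose two sutures are meridians of $K$. As $r$ is not the meridian of $K$, these sutures do not bound discs in $V$, and a meridian disc of $V$ decomposes it into a ball with one suture. The construction of Lemma \ref{pullback} gives the familiar foliation of $V$ by a stack of saddles. It is transverse to the core, and all its leaves other than the two tubes are non-compact.

\medskip
\textbf{Step 2:} Matching along $A(\mu_1)$ and $A(\mu_2)$.

Let $h_i$ and $s_i$ be the holonomies on $A(\mu_i)$ of the foliations of $N$ and $V$, all measured along the same oriented meridian of $K$. Add to $V$ a flat collar over its tube $R_-(V)$, with holonomy $\id*h_1*h_2$. The holonomy of $V$ on $A(\mu_i)$ becomes
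\[
\id*h_1*h_2*s_i .
\]
Add to $N$ flat collars over $P_-$ and $P_+$. Their holonomies around $\mu_1$ and $\mu_2$ can be chosen freely. Over $P_-$ take $\id$ and $\id*h_1$, and over $P_+$ take $h_2*s_1$ and $s_2$. The holonomies from the two sides of each $A(\mu_i)$ now agree.

Each of these annuli contains an interval of closed leaves, in which we can perform Dehn twists. So the leaf-preserving identification can be chosen in the isotopy class of the actual gluing map. We obtain a foliation of the complement of the solid torus $U=G\cup\eta(b)$.

\medskip
\textbf{Step 3:} Filling $U$.

The torus $\partial U$ consists of the tangential annuli $f_0,\dots,f_3$ and four transverse annuli: $v_1$, $v_2$, $v_3$ and the closure $v$ of $\partial\eta(b)\setminus v_0$. Their cores are longitudes of $U$. In the direction of the co-orientation, $v_2$ runs from $f_1$ to $f_2$. So does the staircase
\[
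v_1,\ f_0,\ v,\ f_3,\ v_3 .
\]
Thus $U$ is the product of $S^1$ with a rectangle having a notch in one side. Its bottom is $f_1$, its top is $f_2$, and its sides are $v_2$ and the staircase.

Let $\phi$ be the concatenation of the holonomies of $v_1$, $v$ and $v_3$. Since $v_1$ and $v_3$ are foliated by circles, $\phi$ begins and ends with an interval on which it is the identity. The foliation will extend over $U$, as a flat bundle over an annulus, once the holonomy of $v_2$ is conjugate to $\phi$. As in Step 2, the interval of closed leaves takes care of the isotopy class of the identification.

At present the holonomy of $v_2$ is the identity. We change it by refoliating $L\times I$. Let $c$ be a boundary circle of $L$ lying in $v_2$.

Suppose first that $L$ is non-compact or has positive genus. Then $L\times I$ can be refoliated with any holonomy around $c$, and with no change near the rest of $\partial L\times I$. In the first case, we cut and reglue along a proper ray starting at $c$; in the second, we use a commutator. Take this holonomy to be $\phi$. The holonomy of $v_2$ becomes $\id*\phi*\id\cong\phi$, as required.

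Now suppose that $L$ is compact and planar. It misses $A(\mu_1)\cup A(\mu_2)$. Its boundary circles on $v_2$ are coherently oriented and $b$ has infinite order in $H_1(N)$, so it has a boundary circle $c'$ on $v_1\cup v\cup v_3$. Cut and reglue along an arc from $c$ to $c'$, using a homeomorphism $\psi$. The two holonomies become
\[
\id*\psi*\id\qquad\text{and}\qquad x*\psi^{\pm1}*y .
\]
Here $x$ and $y$ do not depend on $\psi$, and $x$ begins and $y$ ends with an interval on which it is the identity. Following \cite[Lemma 2.1]{G4}, define $\psi$ by substituting $x*\psi^{\pm1}*y$ for $\psi$ infinitely often, on nested intervals that shrink to a point. Then
\[
x*\psi^{\pm1}*y\ \cong\ \psi\ \cong\ \id*\psi*\id ,
\]
as required. In either case we obtain a co-oriented foliation $\mathcal F$ of $S^3_r(K)$.

\medskip
\textbf{Step 4:} Tautness.

A closed leaf of $\mathcal F$ is a union of compact leaves of the foliations of $N\setminus G$, $W$, $V$ and $U$, glued along circles. None of these is a disc: the compact leaves in $V$ and $U$ are annuli, $b$ bounds no disc in $W$, and the compact leaves in $N\setminus G$ have negative Euler characteristic. The last statement remains true after our changes, since each new compact leaf is a copy of $P_\pm$ or of $L$.

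A closed leaf that meets $V$ or $U$ continues into $N\setminus G$, and so has negative Euler characteristic. The same is true of a closed leaf contained in $W$, because the foliation there is good. Thus $\mathcal F$ has no sphere or torus leaf. In a closed oriented 3-manifold, a leaf of a co-oriented foliation that meets no closed transversal is a torus \cite{Go}. Hence $\mathcal F$ is taut.

Finally, the core of $V$ is transverse to $\mathcal F$. Removing a small neighborhood of it gives a co-oriented taut foliation of the exterior of $K$ that meets the boundary in circles of slope $r$.
\end{proof}

\section{Knots with unknotting number one}\label{applications}

\begin{proof}[Proof of Corollary \ref{further}]
(1) Let $K'$ be the result of the crossing change. Then $K$ is obtained from $K'$ by replacing a trivial tangle with a clasp, which is a linked proper replacement. Given a standard Seifert surface for $K'$, replace its two discs in $B$ by a Hopf band. This produces a Seifert surface for $K$ whose genus is larger by one. So if $g(K)\ge g(K')+2$, then no standard Seifert surface for $K'$ has minimal genus, and Theorem \ref{main} applies.

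(2) The part outside $B$ of a standard disc bounded by the unknot is a parallelism between the two outer strands. So no standard disc exists, and Theorem \ref{main} applies.

(3) The two rational tangles are different, so the replacement is linked. By Theorem \ref{main}, we may assume that the unknot bounds a standard disc. The union of $B$ and a neighborhood of the resulting parallelism is a solid torus with meridian $b$, containing $K$ with winding number zero. If this solid torus is unknotted, then the outer tangle is rational and $K$ is two-bridge. Suppose it is knotted. An innermost disc argument with $P_\pm$ shows that $b$ bounds no disc in it missing $K$, since $b$ bounds no disc in $W$. So its boundary is an essential torus in the exterior of $K$, and $K$ is not hyperbolic. Both possibilities were excluded.
\end{proof}

\begin{unknottingtheorem}
Every knot with unknotting number one, other than the two trefoils, is persistently foliar.
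\end{unknottingtheorem}

\begin{proof}
Let $K$ have unknotting number one. If $g(K)\ge2$, apply Corollary \ref{further}(1).

If $g(K)=1$, then $K$ is a doubled knot, by Scharlemann and Thompson \cite[Corollary 3.2]{ST}. If its companion is non-trivial, Santoro \cite[Section 1]{Sa1} constructs a co-oriented taut foliation of its exterior with each non-meridional boundary slope, for any framing of the double.

Otherwise, $K$ is a twist knot. It then bounds a genus one surface obtained by plumbing a Hopf band to an unknotted band with $m\ne0$ full twists. If $|m|\ge2$, then $K$ is persistently foliar by \cite{DR1}. If $|m|=1$, then $K$ is a trefoil or the figure-eight knot, and the latter is persistently foliar by \cite{Ro}.
\end{proof}

The trefoils have lens space surgeries, so they are not persistently foliar. The conjecture of Delman and Roberts therefore holds for every knot with unknotting number one.

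\end{document}
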